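\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Fc}{F_{\mathrm{cut}}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title{The Lov\'asz-Theta Function of $G(n,p)$:\\ Exact Constant and a Power-Saving Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
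Potechin and Xu recently proved that the Lov\'asz-Theta function of $G(n,\frac12)$ is $(1+o(1))\sqrt n$ with high probability. Their relative error is $(\log\log n)^{-1+o(1)}$, and their result covers only $p=\frac12$. We find the leading constant for general $p$ and make the error polynomially small. There are absolute constants $c,C>0$ such that, if $d=np(1-p)\ge\log^C n$, then with high probability
\[
\vartheta(G(n,p))=(1\pm d^{-c})\,\kappa(p)\sqrt n .
\]
Here $\kappa(p)$ is an explicit expression in truncated moments of the semicircle law, and it is not the natural guess $\sqrt{(1-p)/p}$. In particular, $\vartheta(G(n,\frac12))=\sqrt n+O(n^{1/2-c})$.

Our witness comes from a matrix iteration which alternates a spectral function with an entrywise product. The analysis has two parts:
\begin{enumerate}
\item The iterates are jointly semicircular up to polynomially small errors, for long enough that the iteration converges to polynomial accuracy.
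\item On a random graph, a PSD matrix which satisfies the dual constraints approximately in Frobenius norm already bounds $\vartheta$. No bound on the spectral norm of the iterates is needed.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Semidefinite relaxations give efficiently computable bounds on hard combinatorial quantities, and random instances are a standard test of how much they lose. For the independence number, the basic relaxation is the one introduced by Lov\'asz \cite{Lov79}.

\begin{definition}[Lov\'asz-Theta SDP]\label{def:theta}
For a graph $G=([n],E)$,
\[
\vartheta(G):=\max\Big\{\sum_{i,j}X_{ij}\ :\ X\succeq0,\ \Tr X=1,\ X_{ij}=0\ \ \forall\{i,j\}\in E\Big\}.
\]
\end{definition}

Juh\'asz \cite{Juh82} showed that for fixed $p$, the ratio of $\vartheta(G(n,p))$ to $\sqrt{n(1-p)/p}$ lies in $[\frac12-o(1),2+o(1)]$ with high probability. Coja-Oghlan \cite{Coj05} found the order of magnitude for sparse graphs, and concentration was studied in \cite{Coj05,AB11}. For graphs of large constant degree $d$, the associated vector chromatic number is about $\frac12\sqrt d$ \cite{BKM19,BT19}.

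In the dense regime, progress has been confined to $p=\frac12$. Feige and Grinberg \cite{FG25} gave heuristic arguments for an upper bound of $1.55\sqrt n$. Potechin and Xu \cite{PX26} then proved the sharp result $\vartheta(G(n,\frac12))=(1+o(1))\sqrt n$. Their relative error is $\tilde O(1/D)$, where $D=\Theta(\log\log n/\log\log\log n)$. Chen, Hu, Hu, Wang and Yang \cite{CHH26} subsequently obtained the same constant for the expectation on random circulant graphs of odd order, without a rate.

At $p=\frac12$, the constant $1$ is suggested by the symmetry between a graph and its complement. That symmetry does not identify the constant at any other density. This leaves the following question.
\begin{center}
What is the leading constant of $\vartheta(G(n,p))$, and how quickly is it approached?
\end{center}

\subsection{Our Results}

\paragraph{A Sharp Bound for $G(n,p)$}
Let $\mathsf x$ be a random variable with the semicircle density $\frac1{2\pi}\sqrt{4-x^2}$ on $[-2,2]$.

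\begin{definition}[The Constant $\kappa(p)$]\label{def:kappa}
For $p\in(0,1)$, let $b=b(p)\in(-2,2)$ be the unique solution of
\[
p=\E[\mathsf x(\mathsf x-b)_+]=\frac1{6\pi}\int_b^2(4-x^2)^{3/2}\,dx .
\]
Set $m_+:=\E(\mathsf x-b)_+$, $m_-:=\E(b-\mathsf x)_+$ and $\kappa(p):=\sqrt{m_-/m_+}$.
\end{definition}

\begin{theorem}[Main Theorem for Lov\'asz-Theta on $G(n,p)$]\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds. Let $p=p(n)$ satisfy $d:=np(1-p)\ge\log^Cn$. For $G\sim G(n,p)$, with high probability,
\[
(1-d^{-c})\,\kappa(p)\sqrt n\ \le\ \vartheta(G)\ \le\ (1+d^{-c})\,\kappa(p)\sqrt n .
\]
\end{theorem}

Since $b(\frac12)=0$ and $\kappa(\frac12)=1$, this strengthens the main theorem of \cite{PX26}.

\begin{corollary}
For $G\sim G(n,\frac12)$, with high probability, $\vartheta(G)=\sqrt n+O(n^{1/2-c})$.
\end{corollary}

The ratio of $\kappa(p)$ to $\sqrt{(1-p)/p}$ tends to $2$ as $p\to0$ and to $\frac12$ as $p\to1$. Thus neither of Juh\'asz's constants can be improved uniformly in $p$. For example, $\kappa(0.1)\approx4.34$, while $\sqrt{0.9/0.1}=3$. The exponent $c$ given by our proof is very small and we do not compute it. We do not treat $d<\log^Cn$.

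\paragraph{Discussion on Techniques and Earlier Work}
Our starting point is the construction of \cite{PX26}. At $p=\frac12$, our fixed-point equation \eqref{eq:ideal} is, up to sign, the one that their recursion expands into graph matrices. The use of Chebyshev coefficients to obtain a contracting scalar recursion is also theirs. Masked spectral functions of the adjacency matrix appear earlier in \cite{FG25}, and \cite{CHH26} uses a related fixed point together with a residual estimate.

We depart from \cite{PX26} by never expanding the iterates. Their expansion reaches degree about $D^D$, which is what limits $D$. We instead track the effect of flipping one edge. This loses only a constant factor per iteration when $p$ is fixed, so we can afford $\Omega(\log n)$ iterations.

Removing the linear part of the nonlinearity is the ``divergence-free'' principle of orthogonal approximate message passing \cite{MP17,DLS23}. Integration by parts against resolvents is standard in random matrix theory \cite{KKP96}. Our rounding step uses a random-projection counting argument familiar from learning theory \cite{AV06}. It plays a role similar to that of restricted isometry in \cite{BBD25}, and to the passage from approximate to exact solutions in ellipsoid fitting \cite{MW26}.

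\section{Preliminaries and Technical Overview}

Throughout, $q=1-p$, $v=pq$, $d=nv$, and $n$ is sufficiently large. The letters $c,C$ denote positive absolute constants which may change from line to line.

Let $\cE=\binom{[n]}2$. We identify a vector indexed by $\cE$ with a symmetric matrix with zero diagonal. We write $\one$ for the all-ones vector in $\R^\cE$, $\one_e$ for a coordinate vector, and $x\circ y$ for the entrywise product. For an $n\times n$ matrix $H$, the vector $H^\circ$ has coordinates $H^\circ_{\{i,j\}}=\frac12(H_{ij}+H_{ji})$.

The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. For a scalar random variable, $\|X\|_2=(\E|X|^2)^{1/2}$. For a random $n\times n$ matrix, $\av H=\frac1n\E\Tr H$.

\subsection{Folklore Bounds}

Define the centered adjacency matrix $\xi\in\R^\cE$ by
\[
\xi_e=\frac{p-1_{e\in E}}{\sqrt v}.
\]
Its entries are independent, with mean $0$ and variance $1$. Every feasible $X$ in Definition~\ref{def:theta} has objective value $\Tr\big(X(I+\sqrt{q/p}\,\xi)\big)$. By a theorem of Vu \cite{Vu07}, if $d\ge C\log^4n$ then $\|\xi\|\le2\sqrt n\,(1+Cd^{-1/4}\log n)$ with high probability. In that case
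\begin{equation}\label{eq:spectral}
\vartheta(G)\le1+2\sqrt{nq/p}\,\big(1+Cd^{-1/4}\log n\big).
\end{equation}
For lower bounds we use the inequality $\vartheta(G)\vartheta(\overline G)\ge n$, valid for every graph \cite{Lov79}.

\paragraph{Our Concrete Target}
A PSD matrix with unit diagonal and entries $-\tau$ on all non-edges certifies $\vartheta(G)\le1+1/\tau$. We only aim to meet these constraints approximately.

\begin{definition}[Approximate Witness]
A $(\tau,\epsilon)$-witness for $G$ is a matrix $Y\succeq0$ with
\[
\sum_i(Y_{ii}-1)^2+\sum_{i\ne j:\ \{i,j\}\notin E}(Y_{ij}+\tau)^2\le\epsilon^2n .
\]
\end{definition}

\begin{theorem}[Approximate Witnesses Suffice]\label{thm:round}
Fix a constant $C_0$, and let $G\sim G(n,p)$ with $nq\ge1$. With high probability, whenever $G$ has a $(\tau,\epsilon)$-witness with $0<\tau\le C_0\sqrt{p/(nq)}$ and $0<\epsilon^2\le p$,
\[
\sqrt{\tau\,\vartheta(G)}\le1+O(\log^{3/2}n)\cdot\Big((\epsilon^2/p)^{1/16}+(nq)^{-1/4}\Big).
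\]
\end{theorem}

We prove this in Section~\ref{sec:round}. The logarithmic loss is harmless because our $\epsilon$ will be polynomially small.

\subsection{The Nonlinearity and Its Chebyshev Coefficients}

Let $P_j(x)=U_j(x/2)$ be the rescaled Chebyshev polynomials of the second kind, which are orthonormal for the law of $\mathsf x$. Write $\hat\varphi_j=\E[\varphi(\mathsf x)P_j(\mathsf x)]$. Define
\[
F(x)=\frac{(x-b)_+-px}{\sqrt v},\qquad \alpha_j=\hat F_j,\qquad \gamma=\sqrt{\frac{m_+m_-}{v}},\qquad K=\frac{100}{v}.
\]
The following facts are verified in Appendix~\ref{app:kappa}.

\begin{lemma}\label{lem:kappa}
\begin{enumerate}
\item We have $m_--m_+=b$, $m_-\ge q/2$, $\kappa(p)\kappa(q)=1$ and $\kappa(p)=\Theta(\sqrt{q/p})$. As $p\to0$, $\kappa(p)\sqrt p=2+O(p^{2/5})$.
\item We have $\alpha_0=m_+/\sqrt v$, $\alpha_1=0$ and $\gamma^2+\sum_{j\ge2}\alpha_j^2=1$.
\item There is an absolute constant $c_0\in(0,\frac12)$ such that $\beta:=\sum_{j\ge2}j\alpha_j^2\le K^{-c_0}$.
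\end{enumerate}
\end{lemma}

\subsection{Our Construction of a Witness Matrix}\label{sec:construction}

\paragraph{Intuition for the Construction}
Suppose that $Q\in\R^\cE$ solves
\begin{equation}\label{eq:ideal}
Q=\xi\circ\big(F(Q)^\circ+\gamma n^{-1/2}\one\big).
\end{equation}
On non-edges $\xi_e=\sqrt v/q$, and for all real $x$,
\begin{equation}\label{eq:negpart}
(b-x)_+=\sqrt v\,F(x)-qx+b .
\end{equation}
So the PSD matrix $(b-Q)_+$ equals $-\sqrt{m_+m_-/n}$ on every non-edge. If $Q$ resembles a Wigner matrix of variance one, the diagonal of $(b-Q)_+$ is close to $m_-$. Dividing by $m_-$ then gives a witness with $1/\tau=\kappa(p)\sqrt n$.

The parameters are chosen to make this resemblance self-consistent. The choice of $b$ gives $\alpha_1=0$, which should decorrelate $F(Q)_e$ from $\xi_e$. The choice of $\gamma$ keeps the variance equal to one. We now define the iteration that we actually analyze.

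\paragraph{Parameters}
We run the iteration in the \emph{dense regime} $v\ge n^{-c_1}$, with
\[
T=\left\lfloor\frac{c_2\log n}{\log K}\right\rfloor,\qquad\eta=K^{-T}.
\]
Three absolute constants are chosen, in this order: a small $c_2$, a large $T_0$, and a small $c_1\le\frac12$ which ensures $T\ge T_0$ throughout the dense regime. Then $n^{c_2/2}\le K^T\le n^{c_2}$. The constants $C$ in Sections~\ref{sec:deloc} and~\ref{sec:evolution} do not depend on these choices.

\paragraph{Smoothing}
For a $K$-Lipschitz function $\varphi$ supported on $[-3,3]$, its Poisson smoothing is
\begin{equation}\label{eq:poisson}
\varphi_\eta(x)=\frac1\pi\int\varphi(y)\,\Ima\frac1{x-y-i\eta}\,dy,
\qquad\|\varphi_\eta-\varphi\|_\infty\le CK\eta\log(1/\eta)\le K^CT\eta .
\end{equation}
Let $\Fc$ agree with $F$ on $[-2,2]$, vanish outside $(-3,3)$, and be linear on the two intervals in between. Set $f=(\Fc)_\eta$. Then $\|f\|_\infty,\|f'\|_\infty\le6/\sqrt v$ and $\|f''\|_\infty\le6/(\eta\sqrt v)$.

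\paragraph{Iterative Construction}
Start from $Z_0=(n-1)^{-1/2}\one$ and define, up to $Q_T$,
\begin{equation}\label{eq:iteration}
Q_{t+1}=\xi\circ Z_t,\qquad
Z_t=\Phi_t(Q_t):=\lambda_t\big(f(Q_t)^\circ-\nu_tQ_t+\gamma n^{-1/2}\one\big)\quad(t\ge1).
\end{equation}
The scalars $\nu_t,\lambda_t$ are deterministic. With $\mu_t$ the expected spectral distribution of $Q_t$, we take
\[
\nu_t=\iint\frac{f(x)-f(y)}{x-y}\,d\mu_t(x)\,d\mu_t(y),
\]
so that $|\nu_t|\le\|f'\|_\infty$. We take $\lambda_t$ to be the largest number in $(0,2]$ for which $\av{Q_{t+1}^2}\le1$. Note that $\av{Q_1^2}=1$.

\subsection{Putting Everything Together}

The next proposition is proved in Sections~\ref{sec:deloc} and~\ref{sec:evolution}.

\begin{proposition}[Witness in the Dense Regime]\label{prop:dense}
If $v\ge n^{-c_1}$, then $Y=(b-Q_{T-1})_+/m_-$ is a $(\tau,\epsilon)$-witness with $\tau=1/(\kappa(p)\sqrt n)$ and a random $\epsilon$ satisfying $\E\epsilon^2\le p\,n^{-c}$.
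\end{proposition}

When non-edges are rare, a single resolvent suffices (Appendix~\ref{app:sparse}).

\begin{proposition}[Witness for Sparse Complements]\label{prop:sparse}
If $q\le2n^{-c_1}$ and $d\to\infty$, then $G$ has a $(\tau,\epsilon)$-witness with $\tau=2(1-d^{-c_1/100})/\sqrt d$ and a random $\epsilon$ satisfying $\E\epsilon^2\le d^{-c_1/2}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove the upper bound, in three cases.
\begin{enumerate}
\item If $v\ge n^{-c_1}$, Proposition~\ref{prop:dense} and Markov's inequality give $\epsilon^2/p\le n^{-c}$ with high probability. Lemma~\ref{lem:kappa} gives $\tau=O(\sqrt{p/(nq)})$, so Theorem~\ref{thm:round} yields $\vartheta(G)\le(1+n^{-c})\kappa(p)\sqrt n$.
\item If $v<n^{-c_1}$ and $p>\frac12$, then $q\le2n^{-c_1}$. Proposition~\ref{prop:sparse} and Theorem~\ref{thm:round} similarly yield $\vartheta(G)\le(1+d^{-c})\sqrt d/2$. Here $d\ge\log^Cn$ absorbs the logarithms. By Lemma~\ref{lem:kappa}, $\kappa(p)\sqrt n=(1+O(q^{2/5}))\sqrt d/2$.
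\item If $v<n^{-c_1}$ and $p<\frac12$, then $p\le2n^{-c_1}$. We use \eqref{eq:spectral} and $\kappa(p)\sqrt n=(2+O(p^{2/5}))\sqrt{n/p}$.
\end{enumerate}
Since $d\le n$, each case gives $\vartheta(G)\le(1+d^{-c})\kappa(p)\sqrt n$. Applying this bound to $\overline G\sim G(n,q)$ gives
\[
\vartheta(G)\ge\frac n{\vartheta(\overline G)}\ge(1-d^{-c})\frac{\sqrt n}{\kappa(q)}=(1-d^{-c})\kappa(p)\sqrt n .\qedhere
\]
\end{proof}

\section{Delocalization of the Iterates}\label{sec:deloc}

In this section and the next, $A\lesssim B$ and $A=O^*(B)$ mean $|A|\le K^{CT}B$. This absorbs fixed powers of $K$, $T$ and $1/\eta$. In inductions over time we keep the constants explicit.

All objects are equivariant under permutations of $[n]$. Hence moments of an entry do not depend on which vertex, or which pair of distinct vertices, indexes it. We refer to this as \emph{symmetry}.

\subsection{Flipping One Edge}

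For a function $X$ of the graph, let $X^{(e)}$ be its value after flipping the pair $e$, and let $\Delta_eX=X^{(e)}-X$. Put $\delta_e=\Delta_e\xi_e$, so that $1\le|\delta_e|=v^{-1/2}\le K$. Also $|\xi_e|\le K$. We use the identity
\begin{equation}\label{eq:ibp}
\E[\xi_eX]=\E[\delta_e^{-1}\Delta_eX],
\end{equation}
which follows by averaging over $\xi_e$. We also use the Efron--Stein inequality \cite[Theorem 3.1]{BLM13}, which for real $X$ implies
\begin{equation}\label{eq:es}
\Var X\le\sum_e\E\big(X-X^{(e)}\big)_+^2 .
\end{equation}

Call a map $\Psi$ \emph{$L$-smooth} if its Jacobian matrix $D\Psi$ has norm at most $L$ and is $(L/\eta)$-Lipschitz in operator norm. Define
\[
\omega(y)=\min\big(|y|,|y|^2/\eta\big).
\]
For an $L$-smooth map, $|\Psi(x+h)-\Psi(x)-D\Psi(x)h|\le2L\,\omega(|h|)$. For $\lambda>0$ we have $\omega(\lambda y)\le\max(\lambda,\lambda^2)\,\omega(y)$.

In an eigenbasis of a symmetric matrix, the derivatives of the matrix function $f$ are given by divided differences \cite[Chapters V and X]{Bha97}. This gives $\|Df[h]\|_F\le\|f'\|_\infty\|h\|_F$ and $\|D^2f[h,h']\|_F\le\|f''\|_\infty\|h\|_F\|h'\|_F$. Hence each $\Phi_t$ is $K$-smooth.

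\begin{definition}[Propagators and Influences]
Let $\Xi$ be the diagonal $\cE\times\cE$ matrix with entries $\xi_e$, and let $J_t=D\Phi_t(Q_t)$. For $s\le t$, put
\[
U_{t,s}=(\Xi J_{t-1})(\Xi J_{t-2})\cdots(\Xi J_s),\qquad U_{t,t}=I,
\]
so that $\|U_{t,s}\|\le K^{2(t-s)}$. Put $a_{0,e}=0$, $a_{t+1,e}=K^3a_{t,e}+|Z_{t,e}|$, and $a_e=a_{T,e}$.
\end{definition}

\begin{lemma}[Linearization]\label{lem:flip}
For $1\le t\le T$, we have $|\Delta_eQ_t|\le Ka_{t,e}$ and $|Z^{(e)}_{t-1,e}|\le a_{t,e}$. Let $y=\Psi(Q_1,\dots,Q_t)$, where $\Psi$ is $L$-smooth with values in a complex coordinate space, and let $D_u$ be its Jacobian with respect to $Q_u$. Then
\begin{equation}\label{eq:lin}
\Delta_ey=\delta_e\sum_{1\le s\le u\le t}Z^{(e)}_{s-1,e}\,D_uU_{u,s}\one_e+\rho_e,\qquad|\rho_e|\le K^3L\,\omega(a_{t,e}).
\end{equation}
Moreover, there is a random nonnegative matrix $M$ with all row and column sums at most $1$ such that, for all weights $w_i\in[0,1]$,
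\begin{equation}\label{eq:weighted}
\sum_{i,e}w_i|\Delta_ey_i|^2\le K^7L^2\Big(\sum_{i,e}w_iM_{ie}a_{t,e}^2+\sum_e\omega(a_{t,e})^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $e$ and write $a_s=a_{s,e}$, so that $a_s\le K^{-3(t-s)}a_t$ for $s\le t$. We have
\[
\Delta_eQ_{s+1}=\xi^{(e)}\circ\Delta_eZ_s+\delta_eZ_{s,e}\one_e=\Xi\,\Delta_eZ_s+\delta_eZ^{(e)}_{s,e}\one_e .
\]
The first expression and $|\Delta_eZ_s|\le K|\Delta_eQ_s|$ give the first two claims by induction.

Let $\rho'_s=\Delta_eZ_s-J_s\Delta_eQ_s$, so that $|\rho'_s|\le2K^3\omega(a_s)$. Unrolling the second expression gives
\[
\Delta_eQ_u=\delta_e\sum_{s\le u}Z^{(e)}_{s-1,e}U_{u,s}\one_e+\sum_{s<u}U_{u,s+1}\Xi\rho'_s .
\]
Summed over $u\le t$, the norms of the last terms are at most
\[
\sum_{s<u\le t}2K^{2(u-s)+2}K^{-3(t-s)}\omega(a_t)\le8K\omega(a_t).
\]
The vector $(Q_1,\dots,Q_t)$ moves by at most $2Ka_t$, so the Taylor remainder of $\Psi$ is at most $8K^2L\omega(a_t)$. This proves \eqref{eq:lin}.

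The matrix $A_s=(2LK^{2(t-s)})^{-1}\sum_{u=s}^tD_uU_{u,s}$ has norm at most $1$ and does not depend on $e$. Therefore
\[
M_{ie}:=\frac12\sum_{s\le t}K^{-(t-s)}|(A_s)_{ie}|^2
\]
has row and column sums at most $1$. The $i$th coordinate of the main term in \eqref{eq:lin} has modulus at most $2KLa_t\sum_sK^{-(t-s)}|(A_s)_{ie}|$. By Cauchy--Schwarz, its square is at most $16K^2L^2a_t^2M_{ie}$. This proves \eqref{eq:weighted}.
\end{proof}

\subsection{Truncated Fourth Moments}

A second-moment bound does not prevent the mass of $Z_t$ from sitting on a few entries. The next lemma rules this out.

\begin{lemma}[Delocalization]\label{lem:deloc}
We have $\|a_e\|_2\lesssim n^{-1/2}$ and $\|\omega(a_e)\|_2\lesssim n^{-1}$.
\end{lemma}

\begin{proof}
Since $\xi_e^2\ge v$ and $\av{Q_{t+1}^2}\le1$, symmetry gives $\E Z_{t,e}^2\le K/n$. This proves the first bound.

Put $S_t=\sum_e\E\,\omega(a_{t,e})^2$. Let $y$ be as in Lemma~\ref{lem:flip} with $L\ge1$. Suppose that $y$ has at most $n^2$ coordinates, each with $\E|y_i|^2\le B/n$. We claim that
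\begin{equation}\label{eq:fourth}
\Sigma:=\sum_i\E\,\omega(y_i)^2\le2B^2\eta^{-2}+(KL)^CS_t .
\end{equation}
Let $w(y)=\min(1,|y|^2/\eta^2)$, so that $\omega(y)^2=|y|^2w(y)$. We need two scalar inequalities, the second for any $A\ge1$:
\[
(\omega(y)-\omega(y'))_+^2\le4w(y)|y-y'|^2,\qquad w(y)a^2\le A^{-1}\omega(y)^2+A\,\omega(a)^2 .
\]
The first holds because $\omega$ is increasing with slope at most $2\sqrt{w(y)}$ on $[0,|y|]$. The second is clear if $a^2\le|y|^2/A$, and otherwise follows from $w(y)\le Aw(a)$.

We have $\E\,\omega(y_i)\le B/(n\eta)$. Apply \eqref{eq:es} to $\omega(y_i)$, and then \eqref{eq:weighted} with $w_i=w(y_i)$. Using the row and column sums of $M$, we get
\[
\Sigma\le B^2\eta^{-2}+4K^7L^2\big(\Sigma/A+AS_t+S_t\big).
\]
Taking $A=8K^7L^2$ proves \eqref{eq:fourth}.

Apply \eqref{eq:fourth} to $y=Z_t$, with $L=B=K$. The recursion for $a_{t+1,e}$ then gives $S_{t+1}\le K^C(S_t+\eta^{-2})$. Since $S_1\le\eta^{-2}$, we obtain $S_T\lesssim1$. The second bound follows by symmetry.
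\end{proof}

Since $a^2\le\omega(a)+\omega(a)^2$, Cauchy--Schwarz gives, for any random variable with $|X|\lesssim1$,
\begin{equation}\label{eq:decor}
\E\big[a_e^2|X|\big]\lesssim n^{-1}\|X\|_2+n^{-2}.
\end{equation}

\subsection{Entries of Resolvents}

Let $R_t(z)=(Q_t-z)^{-1}$, where always $|\operatorname{Re}z|\le3$ and $|\Ima z|=\eta$. A \emph{word} is a product of one or two such resolvents. A word has norm at most $\eta^{-2}$. As a vector of entries, it is an $O^*(1)$-smooth function of $(Q_1,\dots,Q_T)$. The transpose of a word is a word.

\begin{lemma}\label{lem:entries}
For every word $H$ and vertex $i$, \ $\big\|\max_k|H_{ik}-\av H1_{i=k}|\big\|_2\lesssim n^{-1/4}$.
\end{lemma}

\begin{proof}
For $i\ne k$, symmetry gives $\E|H_{ik}|^2\lesssim1/n$. Apply \eqref{eq:fourth} to the off-diagonal entries. As $|H_{ik}|^2\le\eta^{-2}\omega(H_{ik})$, we get $\sum_{i\ne k}\E|H_{ik}|^4\lesssim1$. By symmetry, $\E\max_{k\ne i}|H_{ik}|^4\lesssim1/n$.

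For the diagonal, apply \eqref{eq:es} and \eqref{eq:weighted} to $y=(H_{ii})_{i\in[n]}$. The column sums $X_e=\sum_iM_{ie}$ satisfy $\sum_eX_e^2\le\sum_eX_e\le n$. Using $a^2\le\omega(a)+\omega(a)^2$ again,
\[
\sum_i\Var H_{ii}\lesssim\E\sum_e\big(X_e\,\omega(a_e)+\omega(a_e)^2\big)\le\sqrt{nS_T}+S_T\lesssim\sqrt n .
\]
By symmetry, $\E H_{ii}=\av H$ and $\Var H_{ii}\lesssim n^{-1/2}$.
\end{proof}

\begin{definition}[Flat Matrices]
An equivariant random $\cE\times\cE$ matrix $D$ is \emph{flat} with mean $\mm(D)\in\mathbb C$ if
\[
\|D\|+|\mm(D)|\lesssim1,\qquad\|\Delta_eD\|\lesssim a_e,\qquad\Big\|\max_{e'}\big|D_{e'e}-\mm(D)1_{e'=e}\big|\Big\|_2\lesssim n^{-1/4}.
\]
\end{definition}

\begin{corollary}\label{cor:flat}
For words $H,H'$, the map $h\mapsto(HhH')^\circ$ is flat with mean $\av H\av{H'}$. Each $J_t$ is flat with mean $0$.
\end{corollary}

\begin{proof}
The first two conditions follow from smoothness and Lemma~\ref{lem:flip}. The $(\{i,j\},\{k,l\})$ entry of the first map is
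\[
\tfrac12\big(H_{ik}H'_{lj}+H_{il}H'_{kj}+H_{jk}H'_{li}+H_{jl}H'_{ki}\big).
\]
Replacing $H,H'$ by $\av HI,\av{H'}I$ turns this into $\av H\av{H'}1_{\{i,j\}=\{k,l\}}$. Lemma~\ref{lem:entries} bounds the error uniformly in $\{i,j\}$.

By \eqref{eq:poisson}, $Df(Q_t)[h]=-\frac1\pi\int\Fc(y)\Ima[R_t(y+i\eta)hR_t(y+i\eta)]\,dy$. So $h\mapsto(Df(Q_t)[h])^\circ$ is flat with mean
\begin{equation}\label{eq:nu}
-\frac1\pi\int\Fc(y)\,\Ima\big[\av{R_t(y+i\eta)}^2\big]\,dy=\nu_t .
\end{equation}
The equality holds because the divided difference of $(x-z)^{-1}$ at $x,x'$ is $-(x-z)^{-1}(x'-z)^{-1}$. The term $-\nu_tQ_t$ in \eqref{eq:iteration} cancels this mean.
\end{proof}

\section{Semicircular Behavior and Convergence}\label{sec:evolution}

\subsection{Absence of Memory}

We first show that a perturbation at the pair $e$ does not return to $e$ at a later time.

\begin{lemma}\label{lem:memory}
If $D$ is flat and $1\le s\le t\le T$, then $\|(DU_{t,s})_{ee}-\mm(D)1_{s=t}\|_2\lesssim n^{-1/8}$.
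\end{lemma}

\begin{proof}
The case $s=t$ is immediate from flatness, so let $s<t$. Write $B_{u,s}=J_uU_{u,s}$, so that $U_{t,s}=\Xi B_{t-1,s}$. Assume first that $\mm(D)=0$, and let $D_*$ be a deterministic bound on $\|D\|$. Put
\[
B'=B_{t-1,s},\qquad B=D\Xi B',\qquad x=\|B_{ee}\|_2 .
\]
Let $\Lambda$ be the diagonal matrix with entries $\overline{B_{ee}}$. Then $\sum_e|B_{ee}|^2=\Tr(\Xi B'\Lambda D)$. By symmetry and \eqref{eq:ibp},
\[
x^2=\E\big[\xi_e(B'\Lambda D)_{ee}\big]\le\E\big|\Delta_e(B'\Lambda D)_{ee}\big| .
\]
We perform the flip in two stages. First we replace $\Xi$ by $\Xi^{(e)}$ while keeping $D$ and all $J_u$ fixed, and mark the resulting matrices with a tilde. Then we update $D$ and the $J_u$. The second stage changes each of $B',\Lambda,D$ by $O^*(a_e)$ in norm, so it contributes $O^*(n^{-1/2})$.

The first stage produces $((\tilde B'-B')\Lambda D)_{ee}+(\tilde B'(\tilde\Lambda-\Lambda)D)_{ee}$. We bound these terms separately.
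\begin{enumerate}
\item By telescoping,
\[
\tilde B'-B'=\delta_e\sum_{u=s}^{t-2}B_{t-1,u+1}\one_e\one_e^\top\tilde B_{u,s}.
\]
So the first term has modulus at most $\sum_uK^{2(u-s)+2}|(B_{t-1,u+1})_{ee}|\,|\Lambda D\one_e|$. By symmetry, $\E|\Lambda D\one_e|^2=|\cE|^{-1}\E\|\Lambda D\|_F^2\le D_*^2x^2$.
\item In the same way, $\tilde B-B$ is a sum of at most $T$ rank-one matrices of norm $O^*(1)$. Hence the diagonal entries of $\tilde\Lambda-\Lambda$ have absolute sum $O^*(1)$. The second term is therefore $O^*(\max_{e'}|D_{e'e}|)$, which has expectation $O^*(n^{-1/4})$.
\end{enumerate}
Applying Cauchy--Schwarz to the first term and solving the resulting quadratic inequality,
\begin{equation}\label{eq:memrec}
x\le D_*\sum_{u=s}^{t-2}K^{2(u-s)+2}\|(B_{t-1,u+1})_{ee}\|_2+O^*(n^{-1/8}).
\end{equation}

Take $D=J_t$ and $D_*=K$, and let $x_k=\max_{t-s=k}\|(B_{t,s})_{ee}\|_2$. There is a single $\epsilon_0\lesssim n^{-1/8}$ such that, for all $k\ge0$,
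\[
x_k\le\epsilon_0+\sum_{j=0}^{k-2}K^{2j+3}x_{k-2-j}.
\]
By induction, $x_k\le K^{3k}\epsilon_0\lesssim n^{-1/8}$. Now \eqref{eq:memrec} proves the lemma for every flat $D$ of mean zero. In general, apply this to $D-\mm(D)I$ and note that $(U_{t,s})_{ee}=\xi_e(B_{t-1,s})_{ee}$.
\end{proof}

\subsection{Loop Equations}

Write $r_{t,u}=\av{Q_tQ_u}$.

\begin{lemma}\label{lem:loop}
Let $1\le t,u\le T$, $R=R_t(z)$ and $R'=R_u(z')$. Up to additive errors $O^*(n^{-1/16})$,
\[
r_{t,u}=\av{Z_{t-1}Z_{u-1}},\qquad
\av{Q_tR}=-r_{t,t}\av R^2,\qquad
\av{Q_tRR'}=-\big(r_{t,t}\av R+r_{t,u}\av{R'}\big)\av{RR'} .
\]
\end{lemma}

\begin{proof}
Call a random variable \emph{negligible} if its $L^2$ norm is $O^*(n^{-9/16})$. By Lemma~\ref{lem:deloc}, $\omega(a_e)$ is negligible. By \eqref{eq:decor}, so is $a_eX$ whenever $|X|\lesssim1$ and $\|X\|_2\lesssim n^{-1/8}$.

Combining \eqref{eq:lin}, Corollary~\ref{cor:flat} and Lemma~\ref{lem:memory}, we see that $\Delta_eZ_{s,e}$ is negligible for every $s$. For a word $H$, the Jacobians $D_s$ of $H^\circ$ with respect to $Q_s$ are flat by Corollary~\ref{cor:flat}. The same three results therefore give
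\[
\Delta_eH^\circ_e=\delta_e\sum_s\mm(D_s)Z_{s-1,e}+(\text{negligible}).
\]
The variables $Z_{s,e}$, $H^\circ_e$ and their flipped versions all have $L^2$ norm $O^*(n^{-1/2})$. The product of such a variable with a negligible one has expectation $O^*(n^{-17/16})$.

Since $\xi_e^2=1+\frac{p-q}{\sqrt v}\xi_e$, identity \eqref{eq:ibp} gives
\[
\E[Q_{t,e}Q_{u,e}]=\E[Z_{t-1,e}Z_{u-1,e}]+O^*(n^{-17/16}).
\]
Multiplying by $n-1$ proves the first equation. Similarly,
\[
\av{Q_tH}=(n-1)\,\E[\xi_eZ_{t-1,e}H_e^\circ]=\sum_s\mm(D_s)\,r_{t,s}+O^*(n^{-1/16}).
\]
For $H=R$, the derivative is $h\mapsto-RhR$. For $H=RR'$, the two factors contribute $h\mapsto-RhRR'$ and $h\mapsto-RR'hR'$. Corollary~\ref{cor:flat} gives their means.
\end{proof}

\subsection{Evolution of the Correlation}

We now fix $c_2$ so small that each of the finitely many bounds $O^*(n^{-1/16})$ below is at most $\eta$. This is possible because $K^T\le n^{c_2}$. We write $A\approx B$ if $|A-B|\le K^CT\eta$. As $\eta=K^{-T}$ and $T\ge T_0$, these errors are less than $\frac1{10}$.

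\begin{lemma}[Joint Semicircle Law]\label{lem:semi}
Suppose $r_{t,t}=r_{u,u}=1$ with $t,u\le T-1$, and let $r=r_{t,u}$. For every $K$-Lipschitz $\varphi$ supported on $[-3,3]$,
\[
\av{\varphi(Q_t)}\approx\hat\varphi_0,\qquad\av{\varphi(Q_t)\varphi(Q_u)}\approx\sum_{j\ge0}r^j\hat\varphi_j^2 .
\]
Moreover, $\nu_t\approx0$ and $\|f(Q_t)_{ii}-\alpha_0\|_2\approx0$.
\end{lemma}

\begin{proof}
Let $g=g(z)=\E(\mathsf x-z)^{-1}$. We use the standard identities
\[
1+zg+g^2=0,\qquad\E\big[P_j(\mathsf x)(\mathsf x-z)^{-1}\big]=(-1)^jg^{j+1},
\]
and $|g|\le1$. Taking imaginary parts in $1/g=-z-g$ gives $|g|^{-2}\ge1+\eta$.

Since $Q_tR=I+zR$, Lemma~\ref{lem:loop} gives
\[
(\av R-g)(\av R-1/g)=1+z\av R+\av R^2=O^*(n^{-1/16}).
\]
If $\Ima z=\eta$, then $\Ima\av R>0$ and $\Ima(1/g)\le-\eta$. Hence $\av R=g+O^*(n^{-1/16})$. The case $\Ima z=-\eta$ follows by conjugation.

With $g'=g(z')$, the last equation of Lemma~\ref{lem:loop} becomes $(1/g-rg')\av{RR'}=g'+O^*(n^{-1/16})$. As $|r|\le1$, we have $|1/g-rg'|\ge\eta/3$. So
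\[
\av{RR'}=\frac{gg'}{1-rgg'}+O^*(n^{-1/16})=\sum_{j\ge0}r^jg^{j+1}(g')^{j+1}+O^*(n^{-1/16}).
\]
Integrating these formulas as in \eqref{eq:poisson} proves the first two claims for $\varphi_\eta$. The uniform bound in \eqref{eq:poisson} transfers them to $\varphi$.

By \eqref{eq:nu}, $\nu_t\approx\hat f_1\approx\alpha_1=0$. Finally, Lemma~\ref{lem:entries} and \eqref{eq:poisson} give $\|f(Q_t)_{ii}-\av{f(Q_t)}\|_2\lesssim n^{-1/4}$, and $\av{f(Q_t)}\approx\alpha_0$.
\end{proof}

\begin{lemma}[Convergence]\label{lem:conv}
We have $r_{t,t}=1$ for all $t\le T$ and $\lambda_t\approx1$ for all $t\le T-1$. Moreover,
\[
\av{(Q_T-Q_{T-1})^2}\le4\beta^{T-2}+K^CT^2\eta .
\]
\end{lemma}

\begin{proof}
Suppose $r_{t,t}=r_{u,u}=1$ with $t,u\le T-1$. Expand $\av{Z_tZ_u}$ using \eqref{eq:iteration}. The terms containing $\nu_t$ or $\nu_u$ are $\approx0$. So are the cross terms between $f(Q_t)^\circ$ and $\gamma n^{-1/2}\one$, because $|\sum_{i\ne j}f(Q_t)_{ij}|\le2n\|f\|_\infty$. The same holds with $u$ in place of $t$. Removing the diagonals subtracts $\approx\alpha_0^2$ from $\av{f(Q_t)f(Q_u)}$. Lemmas~\ref{lem:loop} and~\ref{lem:semi} therefore give
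\begin{equation}\label{eq:se}
r_{t+1,u+1}\approx\lambda_t\lambda_u\Big(\gamma^2+\sum_{j\ge2}\alpha_j^2r_{t,u}^j\Big).
\end{equation}

For $u=t$, the bracket equals $1$ by Lemma~\ref{lem:kappa}. Since $r_{t+1,t+1}\le1$, this rules out $\lambda_t=2$. By the definition of $\lambda_t$, we get $r_{t+1,t+1}=1$, and hence $\lambda_t\approx1$. The first two claims follow by induction from $r_{1,1}=1$. Each step starts from the exact identity $r_{t,t}=1$, so errors do not accumulate.

Now take $u=t+1$ in \eqref{eq:se}. As $1-r^j\le j(1-r)$ on $[-1,1]$,
\[
1-r_{t+1,t+2}\le\beta(1-r_{t,t+1})+K^CT\eta .
\]
Iterate from $1-r_{1,2}\le2$, and use $\av{(Q_T-Q_{T-1})^2}=2(1-r_{T-1,T})$.
\end{proof}

\subsection{Verification of the Witness}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $Q=Q_{T-1}$ and $W=\sqrt v\,f(Q)-qQ+bI$. Clearly $Y=(b-Q)_+/m_-$ is PSD.

\emph{$W$ is close to $m_-Y$.}
Let $\varphi$ equal $x^2$ on $[-2,2]$ and decrease linearly to $0$ at $\pm3$, vanishing beyond. Then
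\[
(F-\Fc)^2(x)\le K^2(|x|-2)_+^2\le K^2\big(x^2-\varphi(x)\big).
\]
We have $\av{Q^2}=1$ and $\av{\varphi(Q)}\approx\hat\varphi_0=1$. So \eqref{eq:negpart} and \eqref{eq:poisson} give
\[
\av{(m_-Y-W)^2}=v\,\av{(F-f)^2(Q)}\approx0 .
\]

\emph{Diagonal constraints.}
We have $W_{ii}=\sqrt v\,f(Q)_{ii}+b$ and $\sqrt v\,\alpha_0+b=m_-$. By Lemma~\ref{lem:semi}, $\E(W_{ii}-m_-)^2\approx0$.

\emph{Non-edge constraints.}
Note that $m_-\tau=\sqrt v\,\gamma n^{-1/2}$. On a non-edge $e$ we have $qQ_{T,e}=\sqrt v\,Z_{T-1,e}$, so
\[
W_e+m_-\tau=\sqrt v\,N_e+q(Q_T-Q_{T-1})_e,\qquad N:=f(Q)^\circ+\gamma n^{-1/2}\one-Z_{T-1}.
\]
Since $\lambda_{T-1}\approx1$ and $\nu_{T-1}\approx0$, we have $\av{N^2}\approx0$. Lemma~\ref{lem:conv} bounds the other term.

Finally, $m_-$ and $p$ are both at least $1/K$, and $\beta\le K^{-c_0}$. For $T_0$ large enough, we conclude that
\[
\E\epsilon^2/p\le K^C\big(K^{-c_0(T-2)}+T^2K^{-T}\big)\le K^{-c_0T/2}\le n^{-c_0c_2/4}.\qedhere
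\]
\end{proof}

\section{From Approximate Witnesses to Upper Bounds}\label{sec:round}

The idea is to pair the witness with an optimal primal solution $X$. The error in the witness matters little if $\|X\|_F$ is small, and on a random graph this is forced once the diagonal of $X$ is bounded.

\begin{lemma}[Feasible Matrices Are Spread]\label{lem:spread}
Let $G\sim G(n,p)$ and $L=C\log^3n/p$, for a large enough $C$. With high probability, the following hold for every nonempty $S\subseteq[n]$, with $s=|S|$.
\begin{enumerate}
\item $S$ contains at most $Cs(qs+\log n)$ non-edges.
\item Every PSD matrix $X$ indexed by $S$, with diagonal at most $1$ and vanishing on edges, satisfies $\|X\|_F^2\le Ls$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from the Chernoff bound and a union bound over the at most $n^s$ sets of size $s$.

For the second, write $X$ as the Gram matrix of vectors in the unit ball. Fix a dyadic number $\delta\in[1/n,1/2]$. By the Johnson--Lindenstrauss lemma \cite{JL84}, there are vectors in dimension $O(\delta^{-2}\log n)$ whose Gram matrix is entrywise within $\delta/8$ of $X$. Round their coordinates to multiples of $n^{-4}$. The resulting vectors $y_i$ have coordinates in $[-2,2]$ and satisfy $|y_i\cdot y_j-X_{ij}|\le\delta/4$.

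Let $\mathcal F$ be the set of pairs $\{i,j\}$ with $|y_i\cdot y_j|>\delta/2$. It contains every pair with $|X_{ij}|\ge\delta$, and it contains no edge of $G$. Given $s$ and $\delta$, the possible choices of $S$ and $(y_i)$ form a deterministic list of size at most $\exp(C_1s\delta^{-2}\log^2n)$, for a constant $C_1\ge1$. A fixed set $\mathcal F$ is free of edges with probability at most $e^{-p|\mathcal F|}$. By a union bound, with high probability, for all $S$, $X$ and $\delta$,
\[
\#\big\{\{i,j\}:|X_{ij}|\ge\delta\big\}\le2C_1s\delta^{-2}\log^2n/p .
\]
So each of the $O(\log n)$ dyadic scales contributes $O(s\log^2n/p)$ to $\|X\|_F^2$. The diagonal and the entries below $2/n$ contribute $O(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Work on the event of Lemma~\ref{lem:spread}, and let constants depend on $C_0$. Let $Y$ be the witness and let $X$ be optimal in Definition~\ref{def:theta}. Put $\epsilon_*=\epsilon/\sqrt p\le1$ and $A=\epsilon_*^{-1/2}$. Partition the vertices into
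\[
S_0=\{i:X_{ii}\le A/n\},\qquad S_k=\{i:2^{k-1}A/n<X_{ii}\le2^kA/n\}\quad(k\ge1).
\]
There are $O(\log n)$ nonempty parts. Let $X_k$ be the principal submatrix on $S_k$, and let $\Sigma_k$ be the sum of its entries. The triangle inequality for the Gram vectors of $X$ gives
\[
\sqrt{\vartheta(G)}\le\sum_{k\ge0}\sqrt{\Sigma_k}.
\]

\emph{Light vertices.}
By Lemma~\ref{lem:spread}, $\|X_0\|_F\le A\sqrt{L/n}$. Pad $X_0$ with zeros. Since it vanishes on edges, Cauchy--Schwarz gives
\[
0\le\Tr(X_0Y)\le\Tr X_0-\tau(\Sigma_0-\Tr X_0)+\epsilon\sqrt n\,\|X_0\|_F .
\]
Therefore $\tau\Sigma_0\le1+\tau+A\epsilon\sqrt L\le1+C(nq)^{-1/2}+C\epsilon_*^{1/2}\log^{3/2}n$.

\emph{Heavy vertices.}
Let $k\ge1$ and $s=|S_k|$, so that $s\le n/A$. The diagonal entries of $X_k$ are at most $2\Tr X_k/s$. By Lemma~\ref{lem:spread}, $\|X_k\|_F\le2\sqrt{L/s}\,\Tr X_k$, and $X_k$ has at most $Cs(qs+\log n)$ nonzero entries. By Cauchy--Schwarz and $\tau^2L\le C\log^3n/(nq)$,
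\[
\tau\Sigma_k\le C\tau\sqrt{L(qn/A+\log n)}\,\Tr X_k\le C\log^2n\,\big(\epsilon_*^{1/2}+(nq)^{-1}\big)^{1/2}\Tr X_k .
\]
As $\sum_k\sqrt{\Tr X_k}\le C\sqrt{\log n}$, we get
\[
\sum_{k\ge1}\sqrt{\tau\Sigma_k}\le C\log^{3/2}n\,\big(\epsilon_*^{1/8}+(nq)^{-1/4}\big).
\]
Adding the contribution of $S_0$ completes the proof.
\end{proof}

\appendix

\section{Deferred Details for the Constant}\label{app:kappa}

\begin{proof}[Proof of Lemma~\ref{lem:kappa}]
The derivative of $\E[\mathsf x(\mathsf x-b)_+]$ in $b$ is $-\E[\mathsf x1_{\mathsf x>b}]=-(4-b^2)^{3/2}/(6\pi)$. The function equals $1$ at $b=-2$ and $0$ at $b=2$. This justifies Definition~\ref{def:kappa}, and shows that $2-b=\Theta(p^{2/5})$ as $p\to0$. Let $h(x)=(x-b)_+$.

\emph{Part 1.}
The identity $(b-x)_+=h(x)-x+b$ gives $m_--m_+=b$ and $\E[-\mathsf x(b-\mathsf x)_+]=q$. The latter implies $q\le2m_-$. By the symmetry of $\mathsf x$, it also implies $b(q)=-b(p)$, and hence $\kappa(q)=1/\kappa(p)$.

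For $b>0$ we have $bm_+\le p\le2m_+$. Since $\kappa^2=1+b/m_+$, it follows that $b^2\le p\kappa^2\le4+p$. This gives the asymptotics as $p\to0$. The estimate $\kappa(p)=\Theta(\sqrt{q/p})$ follows from these asymptotics, $\kappa(p)\kappa(q)=1$, and continuity.

\emph{Part 2.}
We have $\hat h_0=m_+$, $\hat h_1=p$ and $\E h(\mathsf x)^2=p-bm_+$. This gives $\alpha_0$ and $\alpha_1$. By Parseval's identity,
\[
v\sum_{j\ge2}\alpha_j^2=p-bm_+-m_+^2-p^2=v-m_+m_- .
\]

\emph{Part 3.}
Let $\mathsf y$ be an independent copy of $\mathsf x$, and put $V=(h(\mathsf x)-h(\mathsf y))/(\mathsf x-\mathsf y)\in[0,1]$. The three-term recurrence gives
\[
\frac{P_j(x)-P_j(y)}{x-y}=\sum_{k+l=j-1}P_k(x)P_l(y).
\]
Hence $\E[VP_k(\mathsf x)P_l(\mathsf y)]=\hat h_{k+l+1}$ when $h$ is replaced by a polynomial. The identity extends to our $h$ by approximating $h'$ boundedly and almost everywhere by polynomials. In particular $\E V=p$, and Bessel's inequality gives
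\[
\beta\le\beta^*(p):=\frac{\Var V}v=1-\frac{\E[V(1-V)]}v<1 .
\]
The function $\beta^*$ is continuous. It satisfies $\beta^*(q)=\beta^*(p)$, since replacing $p$ by $q$ replaces $V$ by $1-V$ in law.

Let $u=2-b$ be small. Then $V=0$ unless $\max(\mathsf x,\mathsf y)>b$, an event of probability $O(u^{3/2})$. Also $V\le\min(1,u/|\mathsf x-\mathsf y|)$. At distance $s$ from a point of $[b,2]$, the semicircle density is $O(\sqrt{s+u})$. Thus
\[
\E V^2\le Cu^{3/2}\int_0^\infty\min(1,u^2/s^2)\sqrt{s+u}\,ds\le Cu^3\le Cp^{6/5}.
\]
So $\beta^*\le Cv^{1/5}$ for small $v$. On compact subsets of $(0,1)$, $\beta^*$ is bounded away from $1$. Together these give $\beta\le(v/100)^{c_0}$ for a small absolute constant $c_0$.
\end{proof}

\section{Deferred Details for Sparse Complements}\label{app:sparse}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
In this proof, set
\[
\sigma=d^{-c_1/100},\qquad g=1-\sigma+i\sigma,\qquad z=-g-1/g,\qquad\eta=\Ima z=\sigma(|g|^{-2}-1)\ge\sigma^2 .
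\]
Let $Q=\xi/\sqrt n$ and $R=(Q-z)^{-1}$. Our witness is $Y=\Ima R/\sigma$, which is PSD.

\emph{Diagonal entries.}
Let $R^{[i]}$ be the resolvent after deleting vertex $i$. The Schur complement formula gives
\[
1/R_{ii}=-z-\sum_{k,l\ne i}Q_{ik}R^{[i]}_{kl}Q_{li}.
\]
Given $R^{[i]}$, the sum has mean $\Tr R^{[i]}/n$. Its variance is at most $C/(d\eta^2)$, because $\E\xi_e^4\le1/v$. By interlacing, $|\Tr R-\Tr R^{[i]}|\le C/\eta$. The vertex-exposure martingale then gives $\Var(\Tr R/n)\le C/(n\eta^2)$. Multiplying the Schur formula by $R_{ii}$, we obtain
\[
\|1+(z+\av R)R_{ii}\|_2\le C\eta^{-2}d^{-1/2}.
\]
Taking expectations and arguing as in Lemma~\ref{lem:semi} gives $|\av R-g|\le C\eta^{-3}d^{-1/2}$. Since $|z+\av R|\ge\eta$, the same display bounds the standard deviation of $R_{ii}$. Hence
\[
\|R_{ii}-g\|_2\le C\eta^{-3}d^{-1/2}.
\]

\emph{Non-edge entries.}
Fix $e=\{i,j\}$. Let $R^-$ and $R^+$ be the resolvents when $e$ is forced to be an edge and a non-edge, respectively. As $p\ge\frac12$, the diagonal estimate also holds for $R^-$. For the same reason, symmetry gives $\|R^-_{ij}\|_2\le2\|R_{ij}\|_2\le C\eta^{-1}n^{-1/2}$.

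Turning $e$ into a non-edge increases $Q_e$ by $d^{-1/2}$. The resolvent expansion gives
\[
R^+_{ij}=R^-_{ij}-d^{-1/2}\big(R^-_{ii}R^-_{jj}+(R^-_{ij})^2\big)+O(\eta^{-3}d^{-1}).
\]
Therefore $\|R^+_{ij}+g^2d^{-1/2}\|_2\le C\eta^{-4}(n^{-1/2}+d^{-1})$.

We have $\Ima g=\sigma$ and $\Ima(g^2)d^{-1/2}=\sigma\tau$. Each pair is a non-edge with probability $q$, independently of its $R^+$. Since $nq\le2d$ and $q\le2d^{-c_1}$,
\[
\E\epsilon^2\le C\sigma^{-2}\eta^{-8}\Big(\frac1d+nq\Big(\frac1n+\frac1{d^2}\Big)\Big)\le C\sigma^{-18}\Big(q+\frac1d\Big)\le d^{-c_1/2}.\qedhere
\]
\end{proof}

\end{document}
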